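\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\CS}{\mathrm{CS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hol}{Hol}

\title{A linear bound for $b^+$ from bundles of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Background}

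Anti-self-dual connections serve two purposes in four-dimensional topology: they define invariants, and they show that certain manifolds cannot exist. For bundles of rank $N$, the first purpose was taken up by Kronheimer \cite{K}. His calculations agreed with the prediction of Mari\~no and Moore \cite{MM} that the $SU(N)$ invariants of a closed manifold add nothing to the Seiberg--Witten invariants. Higher-rank bundles have since been applied to sutured manifolds and knot groups \cite{DX,DIS}. This paper concerns the second purpose. We prove a restriction on smooth $4$-manifolds by an argument that uses bundles of arbitrarily large rank.

The question is how small $b^+(W)$ can be when $W$ is smooth and its boundary is a given homology sphere. (Topologically, every homology sphere bounds a contractible manifold.) Donaldson's theorem and the invariants of \cite{Fr1,OS} can show that $b^+(W)$ is non-zero. Furuta's inequality \cite{Fu} gives larger bounds if $W$ is spin. For non-spin manifolds, Daemi, Liu and Miller Eismeier \cite{DLM} recently proved that Fr\o yshov's mod $2$ instanton invariant $q_3$ \cite{Fr2} satisfies
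\begin{equation}\label{eq:q3}
 -b^+(W)\le q_3(Y_1)-q_3(Y_0)\le b^-(W)
\end{equation}
for a cobordism $W:Y_0\to Y_1$ between homology spheres, \emph{provided that $H_1(W;\Z)$ has no $2$-torsion}. Since $q_3$ takes the value $m$ on a sum of $m$ Poincar\'e spheres, they deduced that the Dehn surgery number of homology spheres is unbounded. It is not known whether $q_3$ is additive.

The hypothesis on torsion is built into the method. Each positive direction in $H^2(W)$ contributes the Euler class of the adjoint bundle, which is a $2$-torsion class for $SO(3)$, and flat connections arising from $2$-torsion in $H_1(W)$ can cancel the contribution of the trivial connection. For $PU(p)$, with $p$ prime, the corresponding class is $p$-torsion. This suggests choosing the rank after the manifold, as a prime that does not divide the order of its torsion. To do so, one needs estimates on a fixed $3$-manifold that hold uniformly in the rank.

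\subsection{Summary of results}

All manifolds are smooth, compact and oriented. We write $mY$ for the connected sum of $m\ge1$ copies of $Y$.

\begin{theorem}\label{thm:fill}
There is a knot $K\subset S^3$ whose $+1$ surgery $Y$ has the following property. For every $m$, every $4$-manifold $W$ with boundary $mY$ has $b^+(W)>m/8$.
\end{theorem}

Nothing is assumed about the fundamental group, the homology or the spin structures of $W$. The trace of the surgeries has $b^+=b_2=m$, so the order of growth is correct. Because the bound is linear and has no hypothesis, it yields an additive counterpart of \eqref{eq:q3} on the rational homology cobordism group $\Theta^3_\Q$.

\begin{theorem}\label{thm:hom}
There is a homomorphism $\Phi:\Theta^3_\Q\to\R$, with $\Phi(Y)\ge1/8$, such that
\[
 -b^-(W)\le\Phi(Y_1)-\Phi(Y_0)\le b^+(W)
\]
for every cobordism $W:Y_0\to Y_1$ between rational homology spheres.
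\end{theorem}

\begin{corollary}\label{cor:surgery}
If Dehn surgery on a link of $k$ components is rationally homology cobordant to $mY$, then $k>m/8$.
\end{corollary}

These results come from an inequality for closed manifolds. Let $s_1,s_2,\dots=2,3,7,43,1807,\dots$ be Sylvester's sequence, with $s_{j+1}=s_1\cdots s_j+1$. Let $V_r$ be the negative-definite star-shaped plumbing bounded by the Seifert homology sphere
\[
 Y_r=\Sigma(s_1,\dots,s_{r-1},s_r-2).
\]
Its central weight is $-(r-1)$ and all its other weights are $-2$. Thus $V_3$ is the $E_8$ plumbing.

\begin{theorem}\label{thm:closed}
For all sufficiently large $r$, a closed connected $4$-manifold $X$ that contains $m\ge 1$ disjoint copies of $V_r$ has $b^+(X)>m/8$.
\end{theorem}

The proof compares two facts about $SU(p)$ connections of instanton number zero on $X$. First, the trivial connection contributes a non-zero mod $p$ count. As a result, solutions persist under any perturbation of the equations, in a suitable family with $(p^2-1)b^+(X)+2$ parameters (section~\ref{sec:count}). Second, the Chern--Simons functional of $Y_r$ has a perturbation at all of whose critical points the index on $V_r$ falls short by at least $0.14\,p^2$ (sections~\ref{sec:perturb} and~\ref{sec:index}). Stretching $X$ along the copies of $Y_r$ gives the inequality (section~\ref{sec:neck}).

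Several ingredients are borrowed. The role of the Euler class is modelled on \cite{Fr2,DLM}. Fintushel and Stern's instanton obstruction \cite{FS} already applies to the manifolds $Y_r$. We avoid reducible connections by using a torus with non-zero flux, as in \cite{K,KM}. The perturbations are of Floer's type \cite{BD}, and the Fourier analysis on a Seifert manifold is in the spirit of \cite{MOY}. The main new step is the index estimate, Proposition~\ref{prop:index}.

\section{A perturbation on a Seifert manifold}\label{sec:perturb}

\subsection{Conventions}

We use the norm $|\xi|^2=\tr(\xi\xi^*)$ on matrices, except where the operator norm is specified. The Chern--Simons functional $\CS$ is normalized to have gradient $*F_A$. The charge of a connection on a $4$-manifold is $\kappa=(8\pi^2)^{-1}\int\tr(F\wedge F)$, computed from the traceless part of $F$. On a cylinder, $4\pi^2\kappa$ is the drop in $\CS$.

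Let $V^+$ be obtained from a $4$-manifold $V$ by attaching a cylindrical end. For a connection that is equal to $A$ along the end, the operator $d^*\oplus d^+$ has the form $\partial_t+\cD_A$ there, where
\[
 \cD_A(\phi,\beta)=(-d_A^*\beta,\ -d_A\phi+*d_A\beta).
\]
If $\cM$ is a bounded self-adjoint perturbation of $\cD_A$, we write $i(\cM)$ for the $L^2$ index obtained by using $\partial_t+\cM+\epsilon$ on the end, for small $\epsilon>0$. We use two standard properties \cite{D}. The quantity $4N\kappa-i(\cM)$ depends only on $A$ and $\cM$, not on the extension of $A$ over $V$. Also, $i$ changes by spectral flow. In particular, if $\cM\le\cM'+R$ with $R$ of finite rank, then
\begin{equation}\label{eq:mono}
 i(\cM)\le i(\cM')+\operatorname{rank}R.
\end{equation}

\subsection{The geometry of $Y_r$}

Take $r\ge6$. Put $a_j=s_j$ for $j<r$, and $a_r=s_r-2$. These integers are pairwise coprime, and
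\begin{equation}\label{eq:e}
 \sum_{j=1}^r\frac1{a_j}=1+e,\qquad e=\frac1{a_1\cdots a_r}.
\end{equation}
Let $B$ be the $2$-sphere with cone points of orders $a_j$, and let $L$ be the orbifold line bundle of degree $e$. Every orbifold vector bundle on $B$ is topologically a sum of powers of $L$ \cite{FuS}. The Riemann--Roch formula reads
\begin{equation}\label{eq:RR}
 \chi(L^k)=1-k+\sum_j\lfloor k/a_j\rfloor .
\end{equation}

The manifold $Y_r$ is the unit circle bundle of $L^{-1}$. Let $Z$ generate the circle action, with period $2\pi$, and let $\eta$ be a connection form with $\eta(Z)=1$. Then $\int_Bd\eta=2\pi e$, and the functions $s$ with $Zs=iks$ are the sections of $L^k$. We use the metric $\eta^2+g_B$. The orientation as the boundary of $V_r$ is $\eta\wedge\mathrm{vol}_B$. Write $d\eta=\lambda\,\mathrm{vol}_B$.

Set $a=a_5=1807$. The fiber of order $a$ has a neighborhood
\[
 U=(D^2\times\R/2\pi\Z)/\Z_a,\qquad (z,\psi)\sim(e^{-2\pi i/a}z,\ \psi+2\pi/a),
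\]
lying over a disk $\Delta\subset B$. From now on, $C$ denotes a constant that is independent of $r$, of the rank $N$, and of the parameters $\sigma$ and $m$ below.

\begin{lemma}\label{lem:metric}
We can choose $g_B$ and $\eta$ so that $U$ has the standard flat metric with $\eta=d\psi$, the area of $B$ is at most $C$, and $0\le\lambda\le Ce$, and so that functions on $B$ satisfy
\[
 \|u\|^2\le C\bigl(\|u\|^2_{L^2(\Delta)}+\|du\|^2\bigr),
 \qquad
 \int\lambda|u|^2\le Ce\|du\|^2\quad\text{if }\int\lambda u=0 .
\]
\end{lemma}

\begin{proof}
Fix a metric with just one cone point, of order $a$, that is flat near $\Delta$. Fix a non-negative $2$-form $\omega$ of integral $1$, supported in a small disk away from $\Delta$, and take $d\eta=2\pi e\,\omega$. The inequalities hold for this metric.

Place the other cone points away from $\Delta$ and the support of $\omega$. Near the point of order $a_j$, in a conformal coordinate $w$, add to the metric a small multiple of $|w|^{2/a_j-2}|dw|^2$, cut off. The result is an orbifold metric in the same conformal class, so $\|du\|$ is unchanged. By the H\"older and Sobolev inequalities, if the multiples are small enough then $\|u\|^2$ increases by at most the square of the original $L^2_1$ norm.
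\end{proof}

By Kato's inequality, the first estimate also holds for sections of any Hermitian bundle with connection.

\subsection{The perturbation}

The solid torus $U$ is swept out by the loops
\[
 q_z(s)=[e^{-2\pi is/a}z,\ 2\pi s/a],\qquad s\in\R/\Z,\quad z\in D^2 .
\]
Fix a rotation-invariant $2$-form $\nu\ge0$ of integral $1$, supported in the interior of $D^2$. For a small $\sigma>0$ and a connection $A$ in a bundle $E$ of rank $N$, define
\[
 f(A)=\frac{\sigma}{N}\int_{D^2}|\tr\Hol_{q_z}(A)|^2\,\nu .
\]
Then $0\le f\le\sigma N$. The gradient of $f$ has pointwise operator norm at most $C\sigma$, and $|\Hess f(\beta,\beta)|\le C\sigma\|\beta\|^2$. The function $f$ has a maximum at the trivial connection. When $e$ is much smaller than $\sigma$, it makes that connection unstable in the direction of $\eta$.

At a critical point $A$ of $\CS+f$, the Hessian $\cH=*d_A+\Hess f$ satisfies $\cH d_A=0$. For a bounded operator $\cK\ge0$ on $0$-forms, set
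\[
 \cD_{A,\cK}(\phi,\beta)=(-\cK\phi-d_A^*\beta,\ -d_A\phi+\cH\beta).
\]
If $\cK$ is positive definite, the kernel consists of the pairs $(0,\beta)$ with $d_A^*\beta=\cH\beta=0$, whatever $\cK$ may be. Hence the index
\[
 j(A)=i(\cD_{A,\cK}),
\]
taken on $V_r$ with coefficients in $\mathfrak{su}(E)$, does not depend on $\cK$. Letting $\cK$ tend to zero gives $i(\cD_{A,0})=j(A)+h^0(A)$, where $h^0(A)$ is the dimension of the stabilizer.

\begin{proposition}\label{prop:index}
There is $\sigma_0>0$ with the following property. Suppose that $\sigma\le\sigma_0$, $e\le\sigma^2$ and $N\ge100$. Then every critical point $A$ of $\CS+f$ in the $SU(N)$ bundle on $Y_r$, with any extension over $V_r$, satisfies
\[
 j(A)+(N^2-1)\le4N\kappa-0.14\,N^2 .
\]
\end{proposition}

For the unperturbed trivial connection, the left-hand side and $\kappa$ are both zero. The gain of $0.14\,N^2$ is therefore due to the perturbation.

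\section{The index estimate}\label{sec:index}

In this section we prove Proposition~\ref{prop:index}. We work with coefficients in $\mathfrak u(E)$. The function $f$ is unchanged by adding a scalar $1$-form to $A$, and the scalar summand has index $-1$. So $\cD_{A,\cK}$ now has index $j(A)-1$.

\subsection{Fourier modes}

\begin{lemma}\label{lem:A0}
If $A$ is a critical point, there is a connection $A_0=A-w\eta$ with $\iota_ZF_{A_0}=0$, such that $w$ and $F_{A_0}$ have operator norm at most $C\sigma$.
\end{lemma}

\begin{proof}
The connection $A$ is flat outside $U$. Inside $U$ we have $F_A=\sigma\Psi\nu$, where $\Psi$ is, up to sign, the gradient of $|\tr|^2/N$ at the holonomy along $q_z$; compare \cite{BD}. This curvature annihilates the tangents to the loops, so their holonomy is a parallel automorphism of $E|_U$. Hence $\Psi$ is parallel, and its operator norm is at most $C$. Write $\iota_Z\nu=-du$, where $u$ is a function of $|z|$ that vanishes near $\partial U$, and take $w=\sigma u\Psi$.
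\end{proof}

Since $\iota_ZF_{A_0}=0$, the holonomy of $A_0$ around the fibers is parallel. Its eigenspaces give a splitting $E=\bigoplus E_c$. On $E_c$, the connection $A_0$ is $it_c\eta$ plus the pull-back of a connection in an orbifold bundle on $B$, for some $t_c\in[0,1)$. The sections of $\Hom(E_c,E_{c'})$ decompose into Fourier modes, on which
\[
 \nabla_Z=i\mu,\qquad \mu\in t_{c'}-t_c+\Z .
\]
Each mode is the space of sections of an orbifold bundle on $B$.

For each pair $(c,c')$, choose a mode with $|\mu|\le1/2$, in such a way that $\mu$ changes sign when $c$ and $c'$ are exchanged. We call these the \emph{low modes}. Their sum is preserved by taking adjoints. It is the space of sections of a bundle of rank $N^2$ on $B$, whose curvature has operator norm at most $C\sigma$. All other modes have $|\mu|\ge1/2$.

Write a $1$-form as $\beta=\xi\eta+\gamma$, with $\gamma$ horizontal. Let $J$ be the Hodge star of $B$, and let $\nabla$ be the horizontal covariant derivative. For any connection, the quadratic form of $\cD$ is $Q+\int\lambda|\xi|^2$, where
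\begin{equation}\label{eq:Q}
 Q=-2\langle\nabla_Z\phi,\xi\rangle+\langle\gamma,J\nabla_Z\gamma\rangle
 -2\langle\gamma,\nabla\phi+J\nabla\xi\rangle .
\end{equation}
From now on $Q$ refers to $A_0$. On a complexified mode, put $u=\phi+i\xi$ and $v=\phi-i\xi$. Then $Q$ is the sum of the two forms
\begin{equation}\label{eq:blocks}
\begin{gathered}
 \mu\bigl(\tfrac12\|u\|^2-\|\gamma^{0,1}\|^2\bigr)-2\operatorname{Re}\langle\gamma^{0,1},\bar\partial u\rangle,\\
 -\mu\bigl(\tfrac12\|v\|^2-\|\gamma^{1,0}\|^2\bigr)-2\operatorname{Re}\langle\gamma^{1,0},\partial v\rangle .
\end{gathered}
\end{equation}
In each form, the diagonal and off-diagonal parts anticommute. So the eigenvalues have absolute value at least $|\mu|$, whatever the connection on $B$ may be.

We shall compare $\cD_{A,\cK}$ with a \emph{reference operator} $\cM_0$. It is given by $Q$ on the modes that are not low, and on the low modes by
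\[
 \|\gamma\|^2-\|\phi\|^2-\|\xi\|^2-2\langle\gamma,\nabla\phi+J\nabla\xi\rangle .
\]
This is the first form in \eqref{eq:blocks} at $\mu=-1$ plus the second at $\mu=1$. In particular, $\cM_0$ is invertible.

\subsection{The index of the reference operator}

Deform the connections on $B$ to sums of the standard connections on powers of $L$, keeping the $t_c$ fixed. The operator $\cM_0$ remains invertible. The Chern--Simons invariant does not change, because both the variation and the curvature are horizontal. The holonomy $x$ of $A_0$ around the core of $U$ also keeps its conjugacy class.

At the end of the deformation, the connection is a sum of connections $d+iT_k\eta$ in trivial line bundles, for real numbers $T_1,\dots,T_N$. The eigenvalues of $x$ are therefore $e^{-2\pi iT_k/a}$. For each ordered pair $(k,k')$, write
\[
 T_{k'}-T_k=l_{kk'}+\mu,\qquad l_{kk'}\in\Z,
\]
where $\mu$ is the value on the corresponding low mode. That mode consists of the sections of $L^{-l_{kk'}}$.

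Define a non-negative function $g_j$ on $\Z/a_j$ by
\[
 g_j(0)=\frac1{a_j},\qquad g_j(l)=\frac{(l-1)(a_j-l-1)}{a_j}\quad(0<l<a_j).
\]

\begin{lemma}\label{lem:ref}
We have
\[
 4N\kappa-i(\cM_0)-N^2\ \ge\ \sum_{k,k'}\sum_{j=1}^r g_j(l_{kk'})-C\sigma N^2 .
\]
\end{lemma}

\begin{proof}
Replacing $A$ by $A_0$ changes $4N\kappa$ by at most $C\sigma^2N^2$, and we may then pass to the abelian connection. Extend it over $V_r$ by cutting off $\eta$. Since $\int\eta\wedge d\eta=4\pi^2e$, a pair with $T_{k'}-T_k=l+\mu$ contributes $-e(l+\mu)^2$ to $4N\kappa$. Its contribution to $i(\cM_0)$ depends only on $l$, and we call it $i_l$.

We first show that $i_0=-2$. For the trivial line bundle, the operator $\cD$ with the term $-\tfrac1{10}\|\phi\|^2$ added is invertible. Its index is $-1$, because $b_1(V_r)=b^+(V_r)=0$. On the modes that are not low, it can be deformed to $Q$ through invertible operators. On the low mode, add $s\|\gamma\|^2$ for $0<s\le1$. Eliminating $\gamma$ leaves the form
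\[
 -\tfrac1{10}\|\phi\|^2-s^{-1}\|d\phi\|^2+\int\lambda|\xi|^2-s^{-1}\|d\xi\|^2 .
\]
By Lemma~\ref{lem:metric}, this is non-degenerate with exactly one positive direction. So no eigenvalue crosses zero as $s$ increases, and exactly one crosses downwards when we lower the $\phi$ and $\xi$ terms to those of $\cM_0$. Thus $i_0=-2$.

Next consider a low mode with bundle $F$ and $\mu\ne0$, and pass from $\cM_0$ to $Q$ by varying the parameters in \eqref{eq:blocks}. If $\mu>0$, only the first form has a crossing, and the index increases by $\chi(F)$. If $\mu<0$, only the second has one, and the index increases by $\chi(F^*)$. When $T_{k'}-T_k=l+\frac12$ there are two choices of low mode, and comparing them gives
\[
 i_l+\chi(L^{-l})=i_{l+1}+\chi(L^{l+1}).
\]

Put $\delta(l)=-i_l-1-el^2$. Then $\delta(0)=1$, and \eqref{eq:e} and \eqref{eq:RR} give
\[
 \delta(l+1)-\delta(l)=\sum_j\Bigl(\Bigl\lceil\frac l{a_j}\Bigr\rceil+\Bigl\lfloor\frac{l+1}{a_j}\Bigr\rfloor-\frac{2l+1}{a_j}\Bigr).
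\]
Let $\bar l\in[0,a_j)$ be the residue of $l$. The $j$-th term is $-1/a_j$ if $\bar l=0$, is $1/a_j$ if $\bar l=a_j-1$, and is $(a_j-2\bar l-1)/a_j$ otherwise. In each case it equals $g_j(l+1)-g_j(l)$. Hence
\[
 \delta(l)=\sum_jg_j(l)-e .
\]

For the abelian connection, the left-hand side of the lemma is the sum over all pairs of $\delta(l)-2el\mu-e\mu^2$. Among the pairs belonging to a given $\Hom(E_c,E_{c'})$, the number $\mu$ is constant, and the sum of the numbers $-el$ is the degree of the bundle of low modes. The curvature bound shows that this degree is at most $C\sigma$ times the rank in absolute value. The lemma follows.
\end{proof}

\subsection{Comparison with the Hessian}

\begin{lemma}\label{lem:compare}
If $\sigma$ is small, then
\[
 j(A)-1\le i(\cM_0)+4\bigl(N^2-|\tr x|^2\bigr)+2 .
\]
\end{lemma}

\begin{proof}
Put $\tau=\tr x/N$. Let $\Pi$ be the projection onto the eigenvectors of $x$ on which $\operatorname{Re}(\bar\tau x)\ge1/2$. The eigenvalues of $1-\operatorname{Re}(\bar\tau x)$ are non-negative, with sum $N(1-|\tau|^2)$. So $1-\Pi$ has rank at most $2N(1-|\tau|^2)$.

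\emph{Step 1: the Hessian of $f$ on low modes.} Pull $E$ back to $D^2\times\R$. Trivialize it by $A_0$-parallel transport, first along the radii of $D^2\times0$ and then along $\R$. In this trivialization both $A_0$ and $A$ have size $O(\sigma)$ in operator norm. If $\xi$ is a sum of low modes, then $\xi(z,\psi)=e^{\psi\nabla_Z}\xi(z,0)$, where $\nabla_Z$ is a constant skew operator of norm at most $1/2$.

Let $y\in\mathfrak u(N)$ be $2\pi/a$ times the mean of $\xi(\cdot,0)$ over $D^2$, and set
\[
 \Lambda(\xi)=\bigl((1-\Pi)y,\ \tr(xy)\bigr).
\]
This is a bounded linear map, of real rank at most $4(N^2-|\tr x|^2)+2$. The Poincar\'e inequality on $D^2$ and Lemma~\ref{lem:metric} give
\begin{equation}\label{eq:poincare}
 \|\xi\|^2\le C\bigl(|y|^2+\|\nabla\xi\|^2\bigr).
\end{equation}

In an $A$-parallel frame along $q_z$, the form $\xi\eta$ is $(y+y'+y'')\,ds$. Here $y'=(e^{\psi\nabla_Z}-1)y$ satisfies $|y'|\le(\pi/a)|y|$. The remainder $y''$ has $L^2$ norm at most $C(\|\nabla\xi\|+\sigma\|\xi\|)$, by the Poincar\'e inequality. The holonomy of $A$ along $q_z$ is $x+O(\sigma)$.

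At a connection on the circle with holonomy $x$, the second variation of $|\tr\Hol|^2/N$ in the direction $\zeta(s)\,ds$ is
\[
 \frac2N\Bigl|\int\tr(x\zeta)\Bigr|^2+4\operatorname{Re}\Bigl(\bar\tau\iint_{s>s'}\tr\bigl(x\zeta(s)\zeta(s')\bigr)\Bigr).
\]
This form has norm at most $4$ on $L^2$. At the constant $\zeta=y$ it equals
\[
 \frac2N|\tr(xy)|^2-2\tr\bigl(\operatorname{Re}(\bar\tau x)\,yy^*\bigr)\le-|y|^2+3|\Lambda(\xi)|^2 .
\]
Since $a=1807$, including $y'$ changes the value by at most $|y|^2/50$. Estimating the remaining errors by the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:concave}
 \Hess f(\xi\eta,\xi\eta)\le\sigma\bigl(-\tfrac12|y|^2+3|\Lambda(\xi)|^2\bigr)
 +C\sigma\bigl(\|\nabla\xi\|^2+\sigma^2\|\xi\|^2\bigr).
\end{equation}

\emph{Step 2: an upper bound for the operator.} Take $\cK$ to be $\sigma^{-2}$ on the low modes and $1/10$ on the others. The difference $A-A_0$ is a multiple of $\eta$, so it affects only the first two terms of \eqref{eq:Q}. It changes them by at most $C\sigma(\|\phi\|\,\|\xi\|+\|\gamma\|^2)$.

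Let $\xi_0$ be the low part of $\xi$, and put $\rho=(\phi,\xi-\xi_0,\gamma)$. Recall that $\lambda\le C\sigma^2$. For small $\sigma$, the form of $\cD_{A,\cK}$ is then at most
\[
 Q-\langle\cK\phi,\phi\rangle+\Hess f(\xi_0\eta,\xi_0\eta)+C\sigma^2\|\xi_0\|^2+\tfrac1{10}\|\rho\|^2 .
\]
This form does not couple the low modes to the others. On the others, it differs from $Q$ by a form of norm at most $1/10$, which does not affect the index. On the low modes, it is at most
\begin{equation}\label{eq:low}
 \|\gamma\|^2-2\langle\gamma,\nabla\phi+J\nabla\xi\rangle+\cR(\phi,\xi)+3\sigma|\Lambda(\xi)|^2,
\end{equation}
where
\[
 \cR=-\tfrac12\sigma^{-2}\|\phi\|^2+C\sigma^2\|\xi\|^2+\Hess f(\xi\eta,\xi\eta)-3\sigma|\Lambda(\xi)|^2 .
\]
(The term $-2\langle\nabla_Z\phi,\xi\rangle$ has been absorbed in the first two terms of $\cR$.)

\emph{Step 3: deformation to $\cM_0$.} By \eqref{eq:mono}, omitting the last term of \eqref{eq:low} lowers the index by at most the rank of $\Lambda$. Eliminating $\gamma$ from what remains gives $\cR-\|\nabla\phi+J\nabla\xi\|^2$. Integration by parts and the curvature bound show that
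\[
 \|\nabla\phi+J\nabla\xi\|^2\ge\|\nabla\xi\|^2-C\sigma\|\phi\|\,\|\xi\| .
\]
Combined with \eqref{eq:poincare} and \eqref{eq:concave}, this shows that $\cR-\|\nabla\phi+J\nabla\xi\|^2$ is negative definite when $\sigma$ is small. It stays negative definite as we deform $\cR$ linearly to $-\|\phi\|^2-\|\xi\|^2$. We have thus reached $\cM_0$ through invertible operators.
\end{proof}

\subsection{Counting pairs}

\begin{proof}[Proof of Proposition~\ref{prop:index}]
By the last two lemmas, $4N\kappa-j(A)-(N^2-1)$ is at least
\begin{equation}\label{eq:sum}
 \sum_{k,k'}\Bigl(\sum_jg_j(l_{kk'})-4\Bigl(1-\cos\frac{2\pi(T_{k'}-T_k)}a\Bigr)\Bigr)-C\sigma N^2-2 .
\end{equation}

The term $j=5$ pays for the cosine term. To see this, let $n\le a/2$ be the distance from $l_{kk'}$ to $a\Z$. The cosine term is at most $8\pi^2(n+\frac12)^2/a^2$. For $n\le1$, this is less than $10^{-4}$. For $n\ge2$, it is less than $62n/a$, while $g_5(l_{kk'})\ge n/5$.

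For each of the other $j$, we have $g_j(l)\ge1/a_j$ unless $l\equiv\pm1\pmod{a_j}$. Divide the circle $\R/a_j\Z$ into half-open arcs of length $1/2$, and let $n_\alpha$ be the number of the $T_k$ in the arc $\alpha$. A pair lying in a single arc has $l\equiv0$, and there are $\sum n_\alpha^2$ such pairs. A pair with $l\equiv\pm1$ lies in arcs that are one, two or three steps apart. By the Cauchy--Schwarz inequality, there are at most $6\sum n_\alpha^2$ pairs of this kind. So at least $N^2/7$ pairs have $l\not\equiv\pm1$.

Using \eqref{eq:e}, we conclude that \eqref{eq:sum} is at least
\[
 \Bigl(\tfrac17\bigl(1-\tfrac1{1807}\bigr)-10^{-4}-C\sigma\Bigr)N^2-2 .
\]
This exceeds $0.14\,N^2$ if $\sigma$ is small and $N\ge100$.
\end{proof}

\section{A mod $p$ count}\label{sec:count}

\subsection{The moduli space}

Let $X$ be closed and connected, with $b_1(X)=0$, and write $b=b^+(X)$. Choose an odd prime $p$ that does not divide the order of $H_1(X;\Z)$. Put $N=p$, $\g=\mathfrak{su}(N)$ and $D=N^2-1$.

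Let $X^\sharp$ be $X\#(T^2\times D^2)$, with a cylindrical end attached along $T^3$. We use a $U(N)$ bundle with $c_1$ dual to $\{\mathrm{point}\}\times D^2$, connections of fixed determinant, and gauge transformations of determinant $1$. By \cite[\S6.2]{K}, there are $N$ projectively flat connections on $T^3$, all irreducible and non-degenerate. The charge of a path between two of them lies in $\frac1N\Z$, and the corresponding index is $4N$ times the charge. In particular, every finite-energy solution on $X^\sharp$ is irreducible.

Let $\theta$ be the projectively flat connection that is trivial on $X$ and whose holonomies on $T^2$ are the matrices
\[
 \mathrm{diag}(1,e^{2\pi i/p},\dots,e^{2\pi i(p-1)/p})
 \qquad\text{and}\qquad
 e_k\mapsto e_{k+1}.
\]
These matrices generate a subgroup $\Gamma\cong(\Z/p)^2$ of $PU(N)$. The representation $\g\otimes\mathbb C$ contains each non-trivial character of $\Gamma$ once, and does not contain the trivial character. The elements of $\Gamma$ extend to $\theta$-parallel automorphisms of the adjoint bundle. So $\Gamma$ acts on the space $\mathcal B$ of gauge classes of connections with charge $0$ and the same limit as $\theta$.

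The adjoint local system is acyclic on $T^2$. It follows that
\begin{equation}\label{eq:theta}
 H^1_\theta=0,\qquad H^2_\theta\cong\g^{\,b}
\end{equation}
as representations of $\Gamma$, and the index on $\mathcal B$ is $-Db$.

We allow two kinds of perturbation of the equation $F_A^+=0$. The first is the gradient of a $\Gamma$-invariant cylinder function, cut off along a finite neck \cite[\S3]{KM}. The second is a holonomy perturbation $V_\omega$ of \cite[\S\S3, 5.2]{K}, decaying along the end. We use the following facts from those references. Uhlenbeck compactness holds for the perturbed equations, up to broken trajectories on the ends. The terms $V_\omega$ suffice to make all irreducible solutions regular. The determinant line is orientable.

Let $\tilde S\to S$ be a principal $\Gamma$-bundle over a closed oriented manifold, classified by $u_1,u_2\in H^1(S;\Z/p)$. The group $\Gamma$ acts linearly on the space of perturbations $\omega$, and we let $\omega$ depend equivariantly on $s\in\tilde S$. Define
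\[
 M(S)=\bigl\{([A],s)\in\mathcal B\times\tilde S\ :\ A\text{ solves the equation perturbed by }\omega(s)\bigr\}\big/\Gamma .
\]
Since $\Gamma$ acts freely on $\tilde S$, a generic choice makes this a manifold of dimension $\dim S-Db$. It is oriented, because $\Gamma$ has odd order.

Suppose that $\dim S=Db+2$. Then $M(S)$ is a surface, and a generic path of choices gives a $3$-dimensional cobordism. A bubble, or a trajectory on $\R\times T^3$, lowers the index of the remaining solution by at least $4$. So both the surface and the cobordism are compact. The number
\[
 n(S)=\langle u_1u_2,[M(S)]\rangle\in\Z/p
\]
is therefore independent of the metric and of the perturbations, however large they are.

\subsection{The count is non-zero}

\begin{proposition}\label{prop:count}
There is an $S$ of dimension $Db+2$ with $n(S)\ne0$.
\end{proposition}

\begin{proof}
The unperturbed solutions in $\mathcal B$ are projectively flat. They form the compact set $\Hom(\pi_1X,SU(N))$, on which $\Gamma$ acts by conjugation. A fixed point takes values in the center $\Z/p$, so by our choice of $p$ the only one is $\theta$. By \eqref{eq:theta}, it is isolated.

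Let $R$ be the compact set of the other solutions. The stabilizer of a point of $R$ is cyclic, so it fixes a non-zero vector in $\g$. A partition of unity gives an equivariant, nowhere-zero map from a neighborhood of $R$ to $\g^{\,k}$, for some $k$.

The Euler class $\mathbf e\in H^D(B\Gamma;\Z/p)$ of $\g$ is a product of $D/2$ non-zero linear forms in the Bocksteins $x_1,x_2$ of $u_1,u_2$. So $\mathbf e^{\,b+k}$ contains some monomial $x_1^ix_2^j$ with non-zero coefficient. Let $S'$ be the product of lens spaces $(S^{2i+1}\times S^{2j+1})/\Gamma$, and let $S\subset S'$ be the zero set of a generic section of the bundle associated to $\g^{\,k}$. Then $\dim S=Db+2$, and
\[
 \langle u_1u_2\,\mathbf e^{\,b},[S]\rangle=\langle u_1u_2\,\mathbf e^{\,b+k},[S']\rangle\ne0 .
\]

For a small generic perturbation, $M(S')$ is compact and has two parts, one near $\theta$ and one near $R$. The submanifold $M(S)\subset M(S')$ is dual to $\mathbf e^{\,k}$. That class vanishes on the part near $R$, so this part contributes nothing to $n(S)$. Near $\theta$, the Kuranishi model and \eqref{eq:theta} identify $M(S)$ with the zero set of a section of $\g^{\,b}$ over $S$. Thus $n(S)=\pm\langle u_1u_2\,\mathbf e^{\,b},[S]\rangle$.
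\end{proof}

\section{Stretching the neck}\label{sec:neck}

\subsection{Connected sums}

Suppose that $X$ contains $m$ disjoint copies of $V_r$, and that $\sigma$, $e$ and $N=p$ satisfy the hypotheses of Proposition~\ref{prop:index}. Join these copies by arcs to a smaller copy of $T^2\times D^2$, to obtain
\[
 V_*=V_r\,\natural\cdots\natural\,V_r\,\natural\,(T^2\times D^2)\subset X^\sharp,
 \qquad Y_*=\partial V_*=mY_r\,\#\,T^3 .
\]
Let $f_*$ be the sum of the functions $f$ on the $m$ summands. It is $\Gamma$-invariant. A critical point $A$ of $\CS+f_*$ is flat near the connected-sum spheres. It therefore determines critical points $A_1,\dots,A_m$ on $Y_r$ and a projectively flat connection on $T^3$. In particular, it is irreducible.

\begin{lemma}\label{lem:sum}
At every such critical point, the index on $V_*$ satisfies
\[
 i(\cD_{A,0})\le4N\kappa-0.14\,mN^2 .
\]
\end{lemma}

\begin{proof}
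The manifold $V_*$ is the union of its $m+1$ summands and a cobordism $H$ consisting of $m$ one-handles. The copies of $V_r$ contribute $j(A_k)+h^0(A_k)$ to the index. The summand $T^2\times D^2$ contributes $4N$ times its charge. By Proposition~\ref{prop:index}, it is enough to prove that the index on $H$ is at most $\sum_k(D-h^0(A_k))$. We shall bound the kernel by this number.

Attach cylindrical ends to $H$. Extend $A$ so that it is flat outside the tubes $\R\times U$ and constant along them, and use a product metric on these tubes. Let $d_f\beta$ be $d_A\beta$ plus the spatial $2$-form $*\Hess f_*(\beta)$. The kernel consists of the forms $\beta$ with $d_A^*\beta=0$ and $(d_f\beta)^+=0$ that decay on the incoming ends and are bounded on the outgoing end.

Because $\Hess f_*$ is symmetric and $\cH d_A=0$, the integral of $\tr(d_f\beta\wedge d_f\beta)$ reduces to the boundary terms $\langle\beta,\cH\beta\rangle$ at infinity. These vanish, so $d_f\beta=0$.

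Cutting along the cocores of the handles divides $H$ into pieces $H_0,\dots,H_m$. Each retracts onto an incoming end, with $H_0$ belonging to $T^3$. Integrating the $dt$ component of $\beta$ from $-\infty$ gives $\beta=d_A\psi_k$ on $H_k$. Along the $k$-th cocore, $\psi_k-\psi_0$ is parallel. It thus determines an element of $\g$ modulo the Lie algebra of the stabilizer of $A_k$.

Suppose that all these elements are zero. After adding parallel sections, the $\psi_k$ fit together to give $\beta=d_A\psi$, with $\psi$ bounded on the incoming ends. On the outgoing end, the limit of $\beta$ is exact and coclosed, hence zero. Since $A$ is irreducible, $\psi$ also decays there. Integration by parts now gives $\beta=0$. So the kernel injects into a space of the required dimension.
\end{proof}

\begin{lemma}\label{lem:morse}
There are arbitrarily small $\Gamma$-invariant cylinder functions $f'$ such that $\CS+f_*+f'$ has only non-degenerate critical points.
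\end{lemma}

\begin{proof}
The critical set is compact and consists of irreducible connections. Cylinder functions are $C^2$-dense in the functions on any compact submanifold of irreducible connections \cite[\S5.5]{D}, \cite[\S3]{KM}. By averaging, the same holds for invariant functions on invariant submanifolds. We can therefore follow Wasserman \cite{W} and treat the isotropy groups $\Gamma'\subset\Gamma$ in decreasing order.

Suppose that the critical points with larger isotropy are non-degenerate. Then those with isotropy exactly $\Gamma'$ form a compact set. By the Sard--Smale theorem, a small invariant perturbation makes them non-degenerate within the fixed set of $\Gamma'$, and hence finite in number. At each of them, the kernel of the Hessian is normal to the fixed set. Choose an invariant cylinder function that is $C^2$-close to the squared distance on the Lyapunov--Schmidt slices at these points. Adding a small multiple of it makes the reduced Hessians definite.
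\end{proof}

Fix such an $f'$, and put $\hat f=f_*+f'$. If $f'$ is small enough, each new critical point is close to an old one. The index $i$ is upper semicontinuous, since it counts zero eigenvalues as positive. So Lemma~\ref{lem:sum} shows that a connection on $V_*^+$ asymptotic to any critical point of $\CS+\hat f$ has
\begin{equation}\label{eq:final}
 \ind\le4N\kappa-0.139\,mN^2 .
\end{equation}
We may also assume that $|\hat f|\le2\sigma mN$ and $\|\nabla\hat f\|^2\le C\sigma^2mN$.

\subsection{Closed manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Fix a small $\sigma$, and let $r$ be large enough that $e\le\sigma^2$. Suppose that $X$ contains $m$ copies of $V_r$ and has $b=b^+(X)\le m/8$. By surgery on loops disjoint from the plumbings, we can arrange that $b_1(X)=0$ without changing $b$. Choose a prime $p\ge100$ that does not divide the order of $H_1(X;\Z)$, and take $S$ from Proposition~\ref{prop:count}.

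On $V_*^+$, perturb the equations by $\nabla\hat f$ along the end, cut off near its beginning. Add a small generic term $V_{\omega(s)}$, depending equivariantly on $s\in\tilde S$. All finite-energy solutions are irreducible, because their limits are. So the parametrized moduli spaces are regular. By \eqref{eq:final}, one with charge $\kappa$ has dimension at most
\begin{equation}\label{eq:dim}
 4N\kappa-0.139\,mN^2+Db+2\ \le\ 4N\kappa-0.014\,mN^2+2 .
\end{equation}

Now insert a neck $[0,R_n]\times Y_*$ into $X^\sharp$, with $R_n\to\infty$. Perturb the equations by three terms:
\begin{itemize}
\item $\nabla\hat f$ along the neck, cut off near its two ends;
\item a finite partial sum of $V_{\omega(s)}$, supported in $V_*$ and the neck, converging to the full sum as $n\to\infty$;
\item a generic term that tends to zero.
\end{itemize}
Since $n(S)\ne0$, there is a solution $(A_n,s_n)$ of total charge zero for each $n$.

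Fix $t>1$, and consider the part of $X^\sharp$ beyond $V_*\cup([0,t]\times Y_*)$. Along the neck, $\CS+\hat f$ is decreasing, apart from a total error bounded by the squared $L^2$ norm of the small perturbations. So the neck has charge at least $-C\sigma mN$. On the remainder, including the region where $\nabla\hat f$ is cut off, the charge is at least $-(8\pi^2)^{-1}\|F^+\|^2$. This is also at least $-C\sigma mN$. It follows that the charge of $A_n$ on $V_*\cup([0,t]\times Y_*)$ is at most $C\sigma mN$, uniformly in $t$.

By Uhlenbeck's theorem, a subsequence converges on compact sets, away from bubble points, to a solution on $V_*^+$ for some $s\in\tilde S$. Bubbles carry positive charge, so the limit obeys the same bounds. Hence $\CS+\hat f$ is bounded below along its end. The solution therefore has finite energy and converges to a critical point, and its charge satisfies $\kappa\le C\sigma mN$.

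The constant $C$ is independent of $r$, $m$ and $N$, so we could have chosen $\sigma$ at the outset with $4C\sigma\le0.004$. The dimension \eqref{eq:dim} is then at most $2-0.01\,mN^2$, which is negative. This is a contradiction.
\end{proof}

\subsection{Manifolds with boundary}

\begin{proof}[Proof of Theorem~\ref{thm:fill}]
Fix an $r$ for which Theorem~\ref{thm:closed} holds. The manifold $-Y_r$ bounds the dual plumbing, which has a central vertex of weight $-1$ joined to $r$ vertices of weights $-a_j$. By \eqref{eq:e}, its intersection form has $b^+=1$. The form is also odd and unimodular, so it is $\langle1\rangle\oplus r\langle-1\rangle$.

Slide the $2$-handles to make the linking matrix diagonal, and let $K$ be the attaching circle with framing $+1$. The remaining handles form a negative-definite cobordism from $Y=S^3_{+1}(K)$ to $-Y_r$.

Let $W$ have boundary $mY$; we may assume that it is connected. Attach $3$-handles to separate the summands. Then attach $m$ copies of this cobordism and $m$ copies of $V_r$. The resulting closed manifold has the same $b^+$ as $W$, and Theorem~\ref{thm:closed} applies to it.
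\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
For a rational homology sphere $M$, let $\beta(M)$ be the least value of $b^+$ among the manifolds that it bounds. This is a non-negative, subadditive function on $\Theta^3_\Q$. The limit
\[
 \bar\beta(M)=\lim_{m\to\infty}\beta(mM)/m
\]
therefore exists, and defines a sublinear function on $\Theta^3_\Q\otimes\Q$ with $0\le\bar\beta\le\beta$. Theorem~\ref{thm:fill} gives $\bar\beta(Y)\ge1/8$.

By the Hahn--Banach theorem, there is a $\Q$-linear, real-valued function $\Phi\le\bar\beta$ with $\Phi(Y)=\bar\beta(Y)$. Removing the neighborhood of an arc from a cobordism $W:Y_0\to Y_1$ gives a manifold with boundary $-Y_0\#Y_1$ and the same intersection form. So $\Phi(Y_1)-\Phi(Y_0)\le b^+(W)$. Reversing the orientation gives the other inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surgery}]
Expand each surgery coefficient as a continued fraction whose entries after the first are at most $-2$. The resulting integral surgery has a trace with $b^+\le k$, as in \cite{DLM}. Attach the rational homology cobordism and apply Theorem~\ref{thm:fill}.
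\end{proof}

\section{Further thoughts}

\subsection{The Poincar\'e sphere}

We have not proved Theorem~\ref{thm:closed} for the $E_8$ plumbing. Our argument needs both a fiber of large order and a very small Euler number, and the Poincar\'e sphere has neither. By \cite{DLM}, a closed manifold with no $2$-torsion in $H_1$ that contains $m$ disjoint $E_8$ plumbings has $b^+\ge m$. It is natural to ask whether the same bound holds with no hypothesis. We have not tried to optimize the constant $1/8$.

\subsection{A direct construction of $\Phi$}

The homomorphism $\Phi$ comes from the Hahn--Banach theorem, and we do not know whether it is unique up to scale. There should be an invariant analogous to $q_3$ for each group $PU(p)$, defined using $\Gamma$-equivariant Floer homology. A limit of these invariants as $p\to\infty$ would be a natural candidate for $\Phi$.

Finally, our count involves only instanton number zero. It restricts which closed manifolds exist, but it does not distinguish smooth structures on them, and it is consistent with the prediction of \cite{MM}.

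\end{document}
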